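# Structure constants of the percolation backbone

Claude

*Autonomous unpublished manuscript*

## Abstract

Sun, Xu and Zhuang showed that the annulus crossing probability of the percolation backbone is a series whose exponents are the complex roots of a transcendental equation. They suggested that these roots belong to the spectrum of an unknown conformal field theory. We compute its structure constants. For critical site percolation on the triangular lattice, we find the scaling limit of the normalized probability that three sites lie in one 2-connected component. It equals the imaginary DOZZ formula times an elementary factor, and its value is about $1.28$. We then attach a field to every root, prove that these fields are orthogonal, and give all their three-point constants in closed form. Finally, we expand a four-point function of the backbone in $c=0$ Virasoro conformal blocks. Every root is a pole of the expansion coefficient, with the residue that a conformal field theory requires.

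## 1 Introduction

The 2-connected components of a critical percolation cluster are called *blobs*. They are the building units of the backbone. The probability that a site lies in a macroscopic blob decays with the backbone exponent $\xi=0.35666\ldots$, which Nolin, Qian, Sun and Zhuang [NQSZ23] identified as a transcendental number. Sun, Xu and Zhuang [SXZ24] then computed the corresponding annulus crossing probability. Its expansion involves every nontrivial root of the equation for $\xi$, and all the other such roots are non-real. They asked which conformal field theory (CFT) has this spectrum.

A CFT is specified by its spectrum together with its three-point structure constants. For ordinary clusters, Delfino and Viti [DV11] predicted that the three-point constant is given by the imaginary DOZZ formula. Ang, Cai, Sun and Wu [ACSW21] proved this, and further three-point functions of loop models appear in [ELM26]. For the backbone, the exponents have since been extended to more arms [Cai26], but to our knowledge no structure constant has been computed or conjectured. This paper computes them.

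### 1.1 Main results

We parametrize conformal weights by $h=h(p)=(p^2-1)/24$, and put
$$
w(p)=2\cos\frac{\pi p}{3},\qquad b(p)=\sin\frac{2\pi p}{3}+\frac{\sqrt3}{4}p,\qquad B(p)=\frac{3\sqrt3}{4}\,\frac{\sin(\pi p/2)}{b(p)} .
$$
Let $\mathcal Z=\{p: b(p)=0,\ \operatorname{Re}p>0,\ p\ne2\}$. The map $p\mapsto p^2/12$ sends $\mathcal Z$ onto the set $\mathcal S$ of [SXZ24, Theorem 1.2]. The only real point of $\mathcal Z$ is $p_*=2.29782\ldots$, and $\xi=2h(p_*)$.

Let $U(y)=\Upsilon_\beta(y/\sqrt{24})$, where $\beta=\sqrt{2/3}$ and $\Upsilon_\beta$ is the special function of the DOZZ formula. The function $U$ is entire and satisfies $U(10-y)=U(y)$. Its zeros are $5\pm(5+4m+6n)$ for integers $m,n\ge0$. For $\mathbf p=(p_1,p_2,p_3)$ let
$$
k_0=p_1+p_2+p_3,\qquad k_i=k_0-2p_i\quad(i=1,2,3),\qquad C(\mathbf p)=\prod_{i=0}^3U(5+k_i).
$$
Set $Y_0(\mathbf p)=\frac14\big(J(k_0)-J(k_1)-J(k_2)-J(k_3)\big)$, where
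$$
J(k)=\frac{\sqrt3\,(3k^2+5)\sin\frac{\pi k}{2}-48k\cos\frac{\pi k}{6}+32\sqrt3\,\sin\frac{\pi k}{6}}{288\cos\frac{\pi k}{2}}-\frac{2}{3\sqrt3}\sin\frac{\pi k}{3}.
$$
For $\mathbf p\in\mathcal Z^3$ define, up to sign,
$$
\mathsf C(\mathbf p)^2=\frac{C(\mathbf p)^2\,C(1,1,1)}{\prod_iC(p_i,p_i,1)}\cdot\frac{-4\pi^3\,Y_0(\mathbf p)^2}{\prod_i b'(p_i)}. \tag{1.1}
$$

Consider critical site percolation on the triangular lattice of mesh $\delta$. Let $P_n^\delta(z_1,\dots,z_n)$ be the probability that the sites nearest to $z_1,\dots,z_n$ lie in a common black blob.

**Theorem 1.1.** *For distinct $z_1,z_2,z_3\in\mathbb C$,*
$$
\lim_{\delta\to0}\frac{P_3^\delta(z_1,z_2,z_3)}{\sqrt{P_2^\delta(z_1,z_2)P_2^\delta(z_1,z_3)P_2^\delta(z_2,z_3)}}=|\mathsf C(p_*,p_*,p_*)|\approx1.28 .
$$

The first factor in (1.1) is the square of the imaginary DOZZ formula. At $p_1=p_2=p_3=p_*$ it is about $-49.3$. The direct analogue of the Delfino–Viti formula is therefore not even real, and the second factor is essential.

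The other roots appear in the scaling limit, where a blob is a compact set and the components of its complement are called its *holes*. Let $\mathfrak B$ be the event that $z_1,z_2,z_3$ lie in three distinct holes $F_1,F_2,F_3$ of one blob. Take $(z_1,z_2,z_3)=(0,1,\infty)$, write $h_i=h(p_i)$, let $\mathrm{CR}$ denote conformal radius, and set
$$
X(\mathbf p)=\mathbb E\Big[1_{\mathfrak B}\prod_{i=1}^3\mathrm{CR}(z_i,F_i)^{-2h_i}\Big].
$$
With $e_i(s)=\sinh(p_is)$ and $\{i,j,k\}=\{1,2,3\}$, define
$$
\Psi=\int_{\mathbb R}\frac{e_1e_2e_3\cosh3s}{\sinh2s\,\sinh^23s}\,ds,\qquad 
\Phi_k=\int_{\mathbb R}\frac{e_ie_j\cosh(p_ks)}{\sinh2s\,\sinh3s}\,ds,
$$
$$
Y(\mathbf p)=\frac{2}{3\sqrt3}\prod_i\sin\frac{\pi p_i}{3}+\frac{3\sqrt3}{8\pi}\Psi-\frac1{2\pi}\sum_kb(p_k)\Phi_k. \tag{1.2}
$$
The product $CY$ extends to an entire function (Lemma 4.2). Finally let
$$
G(p)=\beta^{-p/6}\,\Gamma(1-p/3)\,\Gamma(1-p/2)/U(2p).
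$$

**Theorem 1.2.** *Whenever $\operatorname{Re}h_i<\xi/2$ for all $i$,*
$$
X(\mathbf p)=\frac{2\,C(\mathbf p)Y(\mathbf p)}{C(1,1,1)}\prod_{i=1}^3\frac{G(p_i)}{G(1)}\,B(p_i). \tag{1.3}
$$
*For $p_i\in\mathcal Z$, let $\langle p_1,p_2,p_3\rangle$ be the triple residue of $-X$, and let $\langle p_1,p_2\rangle$ be the double residue of $X(\cdot,\cdot,1)$, both taken in the variables $h_i$. Then $\langle p_1,p_2\rangle\neq0$ if and only if $p_1=p_2$, and*
$$
\frac{\langle p_1,p_2,p_3\rangle^2}{\prod_i\langle p_i,p_i\rangle}=\mathsf C(\mathbf p)^2 .
$$

So the residues of $\mathrm{CR}(z,F)^{-2h}$ behave as orthogonal primary fields, one for each root. As a by-product, $\mathbb P[\mathfrak B]=X(1,1,1)=\frac13-\frac{\sqrt3}{4\pi}$.

Our last result shows that these fields propagate in a four-point function. Fix $\Delta=h(p_\Delta)\in[0,\xi/2)$ and $(z_1,\dots,z_4)=(0,x,1,\infty)$. Let $\mathfrak A$ be the event that there are two blobs such that:

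- $z_1$, $z_2$ and the second blob lie in three distinct holes of the first;
- $z_3$, $z_4$ and the first blob lie in three distinct holes of the second.

Let $F_i$ be the hole containing $z_i$ in this description, and put $Z(x)=\mathbb E[1_{\mathfrak A}\prod_i\mathrm{CR}(z_i,F_i)^{-2\Delta}]$.

Let $x(q)=16q+\cdots$ be the modular lambda function on the unit disk $\mathbb D$. The solutions of $x(q)=x$ label the homotopy classes of curves separating $\{0,x\}$ from $\{1,\infty\}$. Accordingly $Z(x)=\sum_{x(q)=x}Z_q$, with $Z_q$ defined in Section 5. Write $x^{h-2\Delta}\mathcal F(h;x)$ for the $c=0$ conformal block with four external weights $\Delta$, where $\mathcal F=1+\frac h2x+\cdots$ is a formal series. Set
$$
\mathcal D(h)=\frac{32\pi\sin(\pi p/3)}{3p}\cdot\frac{X(p_\Delta,p_\Delta,p)^2}{B(p)}\Big(\frac{w(p)b(p)}{\sin\pi p}-1\Big).
$$

**Theorem 1.3.** *For every $\lambda\le-1$ and every holomorphic $g$ on $\mathbb D$,*
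$$
\frac1\pi\int_{\mathbb D}Z_q\,|x(q)|^{4\Delta-2\lambda-2}\,|g(q)x'(q)|^2\,d^2q=\sum_{k\ge0}\mathcal D(\lambda-k)\,\Big|[x^k]\,g\,\mathcal F(\lambda-k;x)\Big|^2, \tag{1.4}
$$
*where $g$ is expanded in powers of $x$ at $q=0$. These identities determine $Z_q$ almost everywhere. For each $p\in\mathcal Z$, the residue of $\mathcal D$ at $h(p)$ is*
$$
\frac{\big(\operatorname{Res}_{h=h(p)}X(p_\Delta,p_\Delta,\cdot)\big)^2}{\langle p,p\rangle}.
$$

Equation (1.4) is the Plancherel form of the expansion
$$
Z_q=\frac1{2\pi i}\int\mathcal D(h)\,|x|^{2h-4\Delta}\mathcal F(h;x)\mathcal F(h;\bar x)\,dh .
$$
The residue is a product of two three-point functions divided by a two-point function, as the conformal bootstrap prescribes.

### 1.2 Proof strategy based on looptrees

Three points have a median in the tree formed by black and white clusters. They also have a median in the tree formed by blobs and white clusters. The first median is understood by [ACSW21]. When it is a black cluster, the second median is a blob unless a single interface traps two or three of the points in distinct bubbles. So $X$ is a known quantity minus four one-loop terms.

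We compute these terms with the Liouville quantum gravity (LQG) method of [ACSW21]. Each side of the loop becomes a stable looptree, and placing marks in distinct bubbles amounts to a Lagrange inversion. In the sum of the four terms the function $b$ appears, and it removes three of the integrals in (1.2) at the roots.

Theorem 1.3 uses the Virasoro action on domains. The Ward identities behind it go back to Chavez and Pickrell [CP14] and were developed by Baverez and Jego [BJ24]. Conformal block expansions for other CLE observables appear in [JSW26, CJSW26]. A positivity argument lets us avoid all estimates on conformal blocks.

### 1.3 Outlook and perspectives

- We do not construct a complete CFT. The fields of the non-real roots are defined by analytic continuation. We also do not prove that the integral for $Z_q$ can be closed into a convergent sum over poles.
- The looptree computation has an analogue for every $\kappa\in(4,8)$. It should give the backbone constants of FK percolation.
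- Theorem 1.1 can be tested by simulation.

**Organization of the paper.** Section 2 reduces $X$ to loop observables and treats the lattice limit. Section 3 evaluates the loop observables. Sections 4 and 5 prove the theorems, using integral identities proved in Section 6.

## 2 Critical percolation, blobs and CLE$_6$

### 2.1 Background

The interfaces converge to the Möbius invariant full-plane CLE$_6$ [Smi01, CN06, GMQ21]. Each loop has a black side and a white side. The components of its complement are its *bubbles*, and each bubble lies on one of the two sides.

Let $W$ be a white cluster and $D$ a component of $\widehat{\mathbb C}\setminus W$. Then $D$ is a Jordan domain, and we call $F=\widehat{\mathbb C}\setminus\overline D$ a *filling* of $W$. Remove from $\overline D$ the maximal fillings contained in $D$. What remains is a *blob*, whose holes are these fillings together with $F$.

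We use the following standard facts; see [NQSZ23, Section 2] and [SXZ24, Sections 2 and 6.2]. Loops and pairs $(W,D)$ are always sampled from counting measure.

**(P1)** Given a loop, its bubbles carry independent copies of CLE$_6$. Given $(W,D)$ and the configuration in $F$, the domain $D$ carries a CLE$_6$ with black boundary.

**(P2)** For a simply connected domain $V$, the intensity of fillings with closure in $V$, together with the configurations inside them, is conformally invariant in $V$. In particular the intensity $\mu$ of the curves $\partial D$ is Werner's SLE$_{8/3}$ loop measure [Wer08].

**(P3)** The macroscopic holes of lattice blobs converge, jointly with the interfaces, to the holes defined above.

**(P4)** In $\mathbb D$ with black boundary, the $(-2h)$-th moment of the conformal radius seen from $0$ equals:

- $S(p):=1/w(p)$ for the outermost loop around $0$, when $h<5/96$ [SSW09];
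- $B(p)$ for the maximal filling containing $0$, when $h<\xi/2$ [SXZ24, Proposition 2.8].

Consider the loops around $0$ that have $0$ on a prescribed side. Write $\rho$ for the conformal radius from $0$ and $R$ for the capacity. By (P4), their intensity per unit of $\log R$ is $1/(4\sqrt3\pi)$. The electrical thickness formula of [ACSW24] then gives, for $h\le0$,
$$
N_6(h):=\mathbb E\sum_{1\le R\le e}\Big(\frac R\rho\Big)^{2h}=\frac{p}{4\sqrt3\,\pi\sin(\pi p/2)} .\tag{2.1}
$$
The same formula shows that the analogous quantity $N_{8/3}(h)$ for $\mu$ is a constant multiple of $p/\sin(\pi p/3)$.

Finally, let $A(\mathbf p)$ be defined as follows. Let $\eta_i$ be the outermost loop separating $z_i$ from the other two points, with $(z_1,z_2,z_3)=(0,1,\infty)$. The three loops border a common cluster $K$. Set
$$
A(\mathbf p)=\mathbb E\Big[1_{\{K\text{ black}\}}\prod_i\mathrm{CR}(z_i,\eta_i)^{-2h_i}\Big].
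$$

**(P5)** For $p_i\in(0,1]$, the ratio $A(\mathbf p)/C(\mathbf p)$ is of the form $\prod_ia(p_i)$ for some function $a$.

This is the conformal radius form of [ACSW21, Theorem 1.4]. Indeed, conditioning on the $\eta_i$ shows that the nesting function there equals $A$ times a product of one-variable functions.

### 2.2 Encoding of blobs by loops

**Lemma 2.1.** *Fix $z$ and sample a filling $F\ni z$. Let $\Xi\ge0$ be a bounded conformally invariant function of $z$ and of the configuration in $\overline F$. Then the conditional expectation of $\Xi$, given $F$ and the configuration in $D$, is a constant.*

*Proof.* By (P1) it suffices to condition on $F$. By Möbius invariance we may assume $z=0$ and $\infty\in D$. Weighting by $\Xi$ gives a second measure on simple loops around $0$. By (P2), both measures satisfy conformal restriction under maps fixing $0$. Such a measure is unique up to a constant factor [Wer08, Section 3]. ∎

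Let $\ell$ be the loop of $W$ that faces $D$. If $z$ is on the white side of $\ell$, put $\eta(z)=\ell$. Otherwise $z$ lies in a black-side bubble of $\ell$, and we let $\eta(z)$ be the outermost loop around $z$ in that bubble.

For $h\le0$, let $\Theta(p)$ be the constant of Lemma 2.1 for $\Xi=(\mathrm{CR}(z,\eta(z))/\mathrm{CR}(z,F))^{-2h}$. Apply this to the maximal filling containing $z$ inside a component of the complement of another white cluster. By (P4),
$$
S=B\,\Theta. \tag{2.2}
$$

Define the loop observables
$$
T_m(\mathbf p)=\mathbb E\sum_\ell1_{E_m(\ell)}\prod_i\mathrm{CR}(z_i,\ell)^{-2h_i},\qquad m=0,1,2,3.
$$
Here $E_0$ is the event that the three points lie in distinct black-side bubbles of $\ell$. For $k\in\{1,2,3\}$, $E_k$ is the event that $z_k$ is on the white side and the other two points lie in distinct black-side bubbles.

**Proposition 2.2.** *For $p_i\in(0,1)$,*
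$$
X=\Big(A\prod_iw(p_i)-T_0-\sum_{k=1}^3w(p_k)T_k\Big)\prod_iB(p_i).
$$

*Proof.* Let $\mathfrak W$ be the event that some white cluster has the three points in three distinct components of its complement. Such a cluster is unique, because any other white cluster lies in the closure of a single component.

We claim that $\mathfrak B=\mathfrak W^c$ almost surely. On $\mathfrak B$, every white cluster lies in the closure of one hole, so $\mathfrak W$ fails. Conversely, suppose $\mathfrak W$ fails. Let $F_1$ be the maximal filling that contains $z_1$ and neither of the other points. If $z_2$ and $z_3$ lay in the same hole of the blob adjacent to $F_1$, they would lie in one component of the complement of that hole's white cluster. This would give a larger filling. Hence $\mathfrak B$ holds.

On $\mathfrak B$ the cluster $K$ contains the blob, so it is black, and $\eta_i$ is the loop $\eta(z_i)$ associated with $F_i$. The event that $F_i$ is the relevant hole, and the data of the other two holes, are determined by $F_i$ and the configuration outside it. Applying Lemma 2.1 three times, $\mathfrak B$ contributes $X\prod_i\Theta(p_i)$ to $A$.

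On $\mathfrak W\cap\{K\text{ black}\}$ the white cluster is not $K$. So exactly one of its loops $\ell$ has at least two of the points on its black side, and one of $E_0(\ell),\dots,E_3(\ell)$ holds. Conversely, each $E_m(\ell)$ implies $\mathfrak W$ and implies that $K$ is the black cluster bordering $\ell$.

For a point on the white side of $\ell$ we have $\eta_i=\ell$. For a point on the black side, $\eta_i$ is the outermost loop around it in its bubble. By (P1) and (P4),
$$
A=X\prod_i\Theta(p_i)+T_0\prod_iS(p_i)+\sum_kT_k\prod_{i\ne k}S(p_i).
$$
Now use (2.2). ∎

### 2.3 The lattice limit

Take $r$ so small that the closed disks $V_i$ of radius $r$ around the $z_i$ are disjoint. Colour the exterior of $V_i$ black, and call the blob containing the exterior the *boundary blob*. Let $\rho_i$ be the conformal radius from $z_i$ of its hole containing $z_i$, with $\rho_i=0$ if $z_i$ belongs to the boundary blob.

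The $\rho_i$ are independent. On $\mathfrak B$ we have $\rho_i\le\mathrm{CR}(z_i,F_i)$, since the part of the blob in $V_i$ belongs to the boundary blob. By (P4), $X$ is therefore finite and holomorphic for $\operatorname{Re}h_i<\xi/2$. Write $X_z$ for the same expectation at general points, and put $\pi_\delta=\mathbb P[\rho_i=0]$.

**Proposition 2.3.** *As $p\uparrow p_*$,*
$$
\lim_{\delta\to0}\frac{P_3^\delta}{\pi_\delta^3}=\lim\frac{X_z(p,p,p)}{(r^{-2h}B(p))^3},\qquad
\lim_{\delta\to0}\frac{P_2^\delta}{\pi_\delta^2}=\lim\frac{X_z(p,p,1)}{(r^{-2h}B(p))^2}.
$$

*Proof.* We adapt the one-arm coupling of [GPS13], which is also used in [Cam24, CF24]. Let $n\in\{2,3\}$ and $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$. Define
$$
H_\varepsilon=\{\rho_i\le\varepsilon_i\ \forall i\le n\},\qquad
I_\varepsilon=\mathfrak B\cap\{\mathrm{CR}(z_i,F_i)\le\varepsilon_i\ \forall i\le n\}.
$$
Let $I_0$ be the event that $z_1,\dots,z_n$ lie in one blob. The events $H_\varepsilon$ are increasing, and $I_\varepsilon\subset H_\varepsilon$, including for $\varepsilon=0$.

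Fix a small $t$ and suppose $\varepsilon_i<t^2/2$. Suppose $\Gamma_i$ is a black circuit around $z_i$ in the annulus of radii $t^2$ and $t$. Then $\{\rho_i\le\varepsilon_i\}$ is the intersection of two events:

- an event depending only on the interior of $\Gamma_i$;
- the event that two disjoint black paths join $\Gamma_i$ to $\partial V_i$, which depends only on the exterior and not on $\varepsilon_i$.

On $H_\varepsilon$, the event $I_\varepsilon$ holds exactly when $\Gamma_1,\dots,\Gamma_n$ lie in one blob. This too depends only on the exteriors. (For $n=2$, the chance that the site of $z_3$ belongs to that blob tends to $0$ with $\delta$.)

Couple an unconditioned configuration with configurations conditioned on $H_\varepsilon$ and on $H_0$, revealing sites one at a time. By FKG we can keep the first below the other two. Reveal sites outwards from each $z_i$ until the innermost black circuit of the unconditioned configuration in the annulus is found. By RSW this succeeds with probability $1-O(t^c)$.

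These circuits are black in all three configurations, and the two conditioned laws agree outside them. Hence
$$
\limsup_{\delta\to0}\big|\mathbb P[I_0\mid H_0]-\mathbb P[I_\varepsilon\mid H_\varepsilon]\big|=O(t^c).
$$
By (P3), the second term converges to its continuum version for almost every $\varepsilon$. So $\mathbb P[I_0\mid H_0]=P_n^\delta/\pi_\delta^n$ converges, and its limit is the limit of the continuum $\mathbb P[I_\varepsilon\mid H_\varepsilon]$ as $\varepsilon\to0$.

Now write $\rho^{-2h}=\int_0^\infty2h\,\varepsilon^{-2h-1}1_{\rho\le\varepsilon}\,d\varepsilon$. The ratios on the right of the proposition become averages of $\mathbb P[I_\varepsilon\mid H_\varepsilon]$ against probability measures in $\varepsilon$. These measures concentrate at $0$, because $B(p)\to\infty$ as $p\uparrow p_*$. ∎

## 3 Liouville quantum gravity and looptrees

### 3.1 Reminder of existing results

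Let $\gamma=\sqrt{8/3}$, $Q=\frac2\gamma+\frac\gamma2$ and $\alpha_i=Q-p_i/\sqrt6$. Thus $p_i=1$ corresponds to $\alpha_i=\gamma$. We write $\mathcal A$ for quantum area and take the cosmological constant to be $m=\frac{\sqrt3}2t^2$, with $t=1$ unless stated otherwise. The notation $\mathrm{QS}$, $\mathrm{QD}$, $\mathrm{LF}$ is as in [SXZ24].

**(L1)** The quantum sphere with three typical points is a multiple of the Liouville field with three $\gamma$-insertions [AHS21]. By the DOZZ formula [KRV20], for $p_i\in(0,1]$ the quantity $\mathrm{LF}_{\mathbb C}^{(\alpha_1,\alpha_2,\alpha_3)}[e^{-m\mathcal A}]$ equals $1/C(\mathbf p)$ times a product of one-variable functions.

**(L2)** We have $|\mathrm{QD}(\ell)|\propto\ell^{-7/2}$ and $\mathrm{QD}(\ell)^\#[e^{-m\mathcal A}]=(1+t\ell)e^{-t\ell}$. The disk with one typical bulk point is a multiple of $\mathrm{LF}_{\mathbb H}^{(\gamma,i)}$. Moreover
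$$
\mathrm{LF}^{(\alpha,i)}_{\mathbb H}(\ell)[e^{-m\mathcal A}]=c(p)\,t^{p/2}\ell^{-1}K_{p/2}(t\ell)
$$
for some $c(p)>0$, where $K_\nu$ is the modified Bessel function [ARS21].

**(L3)** Let $\mathbf n$ be the excursion measure above the infimum of a spectrally positive $\frac32$-stable process, with Lévy measure $\Pi(d\ell)\propto\ell^{-5/2}d\ell$. An excursion codes a looptree. Fill each jump $\ell$ with an independent sample of $\mathrm{QD}(\ell)^\#$, and disintegrate $\mathbf n=\int\mathbf n_L\,dL$ over the duration $L$. By [ACSW24],
$$
\mathrm{QS}\otimes(\text{CLE}_6\text{ loop intensity})\propto\int_0^\infty\mathrm{Weld}(\mathbf n_L,\mathbf n_L)\,\frac{dL}{L}.
$$
The two factors are the black and white sides of the loop, and the disks are its bubbles.

### 3.2 The loop amplitudes

We need one more observable. Let
$$
M(p_1,p_2)=\mathbb E\sum_\ell\mathrm{CR}(z_1,\ell)^{-2h_1}\,\mathrm{CR}(z_2,\ell)^{-2h_2},
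$$
where the sum runs over loops with $z_1,z_3$ on the black side and $z_2$ on the white side. We regard it as having $p_3=1$. Put $\tilde s=\frac{i\pi}3-s$.

**Proposition 3.1.** *There is a positive function $\kappa$ on $(0,1]$ such that each of $T_0,T_k$ (for $p_i<1$) and $M$ (for $p_2<p_1\le1$) equals $C(\mathbf p)\prod_i\kappa(p_i)$ times the corresponding amplitude below:*
$$
\widehat T_0=\frac1{2\pi i}\int_{\mathbb R+\frac{i\pi}6}\frac{e_1e_2e_3\,\sinh2\tilde s}{\sinh^22s\,\sinh3s}\,ds,\qquad
\widehat T_k=\frac1{2\pi i}\int_{\mathbb R+\frac{i\pi}6}\frac{e_i(s)e_j(s)e_k(\tilde s)}{\sinh2s\,\sinh3s}\,ds,
$$
$$
\widehat M=\frac{\sin(\pi p_1/3)\sin(\pi p_2/3)}{3\,(w(p_2)-w(p_1))}.
$$

*Proof.* **Step 1: welding.** Add three typical points to both sides of (L3) and restrict to the event in question. Then change each insertion from $\gamma$ to $\alpha_i$ by the usual Girsanov reweighting inside its bubble; see [ARS21, Theorem 4.6], or [SXZ24, Lemma 5.3] for the same step. This multiplies the loop measure by a constant times $\mathrm{CR}(z_i,\ell)^{-2h_i}$, since $\alpha_i(Q-\alpha_i/2)-2=-2h_i$. For $M$ no change is made at $z_3$.

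Now integrate $e^{-m\mathcal A}$. By (L1), the left side is the observable divided by $C(\mathbf p)$, up to one-variable factors. On the right side, by (L2), an unmarked jump has weight $(1+t\ell)e^{-t\ell}$. A jump marked by $z_i$ has a weight $g_i(\ell)$ which we normalize by
$$
g_i(\ell)\,\Pi(d\ell)=\pi^{-1}\sin(\pi p_i/2)\,t^{p_i/2}K_{p_i/2}(t\ell)\,d\ell .
$$
All one-variable factors and constants are absorbed into $\kappa$.

For a set $I$ of marks, let $f_I(L)\,dL$ be the $\mathbf n$-measure of the duration, weighted by the sum over placements of the marks in distinct jumps. It remains to compute $\int f_If_{I'}\,dL/L$.

**Step 2: Lagrange inversion.** Write $x=\cosh2s$. After a choice of time unit, the Laplace exponent of the weighted process at $t=1$ is
$$
\psi(x)=\int\big(e^{-x\ell}(1+\ell)e^{-\ell}-1+x\ell\big)\Pi(d\ell)=\frac{(2x-1)\sqrt{1+x}}{\sqrt2}=\cosh3s .
$$
The formula $\int_0^\infty K_\nu(\ell)e^{-\ell\cosh\theta}d\ell=\frac{\pi\sinh\nu\theta}{\sin\pi\nu\,\sinh\theta}$ gives
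$$
u_i(x):=\int e^{-x\ell}g_i\,d\Pi=\frac{e_i(s)}{\sinh 2s}.
$$

Give each jump the weight $(1+\ell)e^{-\ell}+\sum_i\epsilon_ig_i(\ell)$, with small $\epsilon_i\le0$. Stop the exponential martingale at the hitting time of $-1$. This shows that $\mathbf n[1-e^{-yL}\prod\text{weights}]$ is the solution $x$ of $\psi(x)+\sum_i\epsilon_iu_i(x)=y$.

Let $x(y)$ be the solution at $\epsilon=0$. Then $y=\cosh3s$ and $x'(y)=\frac{2\sinh2s}{3\sinh3s}$. Lagrange inversion gives, for $I\ne\emptyset$,
$$
\int e^{-yL}f_I\,dL=(-\partial_y)^{|I|-1}\Big(x'\prod_{i\in I}u_i\Big),\qquad\int e^{-yL}Lf_\emptyset\,dL=x'. \tag{3.1}
$$
Thus $L^{1-|I|}f_I$ has Laplace transform $x'\prod_{i\in I}u_i$ for every $I$.

**Step 3: gluing.** In the cases $T_0$ and $T_k$ we have $|I|+|I'|=3$, so
$$
\frac{f_If_{I'}}{L}=(L^{1-|I|}f_I)(L^{1-|I'|}f_{I'}).
$$
Take $|I|\ge2$. The first transform is then integrable on $i\mathbb R$, and the second factor has finite mass. By Fourier inversion,
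$$
\int f_If_{I'}\frac{dL}L=\frac1{2\pi i}\int_{i\mathbb R}\Big(x'\prod_Iu_i\Big)(y)\,\Big(x'\prod_{I'}u_i\Big)(-y)\,dy .
$$
The line $y\in i\mathbb R$ corresponds to $s\in\mathbb R+\frac{i\pi}6$. The map $y\mapsto-y$ corresponds to $s\mapsto\tilde s$, and $\sinh3\tilde s=\sinh3s$. The integrals are therefore $\frac43\widehat T_0$ and $\frac43\widehat T_k$.

For $M$, the point $z_3$ may lie in any black-side bubble, so marking it amounts to applying $-\partial_m$. Put $\tau=t^{3/2}$. At general $t$ the Laplace exponent is $t^{3/2}\psi(x/t)$. Applying $-\partial_\tau$ to it at $t=1$ gives $\sinh s/\sinh2s$, which is $u_3$ for $p_3=1$. So in our normalization the marking operator is $-\partial_\tau$.

By (3.1) and scaling,
$$
f_{\{i\}}(L)=\frac2{3\pi}\sin\frac{\pi p_i}3\;\tau^{p_i/3}K_{p_i/3}(\tau L).
$$
At $\tau=1$ we have $-\partial_\tau\big(\tau^\nu K_\nu(\tau L)\big)=LK_{1-\nu}(L)$. Also
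$$
\int_0^\infty K_{1-p_1/3}K_{p_2/3}\,dL=\frac{\pi^2}{w(p_2)-w(p_1)}.
$$
The glued integral is thus $\frac43\widehat M$. Absorb the common factor $\frac43$ into $\kappa$. ∎

## 4 Derivation of the structure constants

We first express $A$ in the normalization of Proposition 3.1.

**Lemma 4.1.** *For $p_i\in(0,1]$,*
$$
A=C(\mathbf p)\prod_i\kappa(p_i)\cdot\frac2{3\sqrt3}\prod_i\frac{\sin(\pi p_i/3)}{w(p_i)},\qquad
\prod_i\kappa(p_i)=\frac{2}{C(1,1,1)}\prod_i\frac{G(p_i)}{G(1)} .
$$

*Proof.* Let $p_2<p_1$ and $p_3=1$. Consider consecutive loops $\ell,\ell'$ separating $z_1$ from $z_2$, with $\ell$ nearer to $z_1$ and a black cluster between them. That cluster is $K$ exactly when $z_3$ is on the $z_1$-side of $\ell'$ but not on the $z_1$-side of $\ell$.

The indicator of this event is a difference of two indicators. Sum the first by conditioning on $\ell'$, and the second by conditioning on $\ell$. By (P1), (P4) and colour symmetry,
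$$
A(p_1,p_2,1)=\big(S(p_1)-S(p_2)\big)M(p_1,p_2). \tag{4.1}
$$
Together with Proposition 3.1, this is the first formula for $p_3=1$ and $p_2<p_1$. By (P5) and continuity, it holds in general.

To identify $\kappa$, send $z_1$ to $\infty$, $z_2$ to $0$ and $z_3$ to $1$, and let $p_2\uparrow p_1=p$. Loops around $0$ of capacity less than $\frac14$ cannot surround $1$. The remaining loops in $M$ contribute a bounded amount. Hence $M\sim N_6(h)/(2(h_1-h_2))$, and (2.1) and (4.1) give
$$
A(p,p,1)=\frac{\sin(\pi p/3)}{\sqrt3\,w(p)^2\sin(\pi p/2)} .
$$
So $\kappa(p)^2\,C(p,p,1)\sin\frac{\pi p}3\sin\frac{\pi p}2$ is constant.

We have $C(p,p,1)=U(4)^2U(2p+4)U(2p+6)$. With $l(y)=\Gamma(y)/\Gamma(1-y)$, the shift equations of $\Upsilon_\beta$ read
$$
U(y+4)=l(y/6)\beta^{1-y/3}U(y),\qquad U(y+6)=l(y/4)\beta^{y/2-1}U(y).
$$
They show that $G(p)^2C(p,p,1)\sin\frac{\pi p}3\sin\frac{\pi p}2$ is constant too. Thus $\kappa\propto G$, and $A(1,1,1)=\frac12$ fixes the factor. ∎

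The following identities are proved in Section 6.

**Lemma 4.2.**

1. *For $p_i\in(0,1)$, we have $\widehat T_0+\sum_kw(p_k)\widehat T_k=\frac1{2\pi}\sum_kb(p_k)\Phi_k-\frac{3\sqrt3}{8\pi}\Psi$.*
2. *The functions $C\Psi$ and $C\Phi_k$ are entire, and $Y=Y_0-\frac1{2\pi}\sum_kb(p_k)\Phi_k$.*
3. *For $p_3=1$,*
$$
Y+\frac{b(p_1)\Phi_1+b(p_2)\Phi_2}{2\pi}=\frac{b(p_1)\sin\frac{\pi p_2}3-b(p_2)\sin\frac{\pi p_1}3}{3\,(w(p_1)-w(p_2))}.
$$

*Proof of Theorem 1.2.* Insert Proposition 3.1, Lemma 4.1 and Lemma 4.2(1) into Proposition 2.2. This gives (1.3) for $p_i\in(0,1)$. The general case follows by analytic continuation.

Every $p\in\mathcal Z$ is a simple zero of $b$. Indeed, $b=b'=0$ forces $\cos\frac{2\pi p}3=-\frac{3\sqrt3}{8\pi}$, so $p$ would be real, and the real zeros are simple. The zeros and poles of $G(p)$, $\sin\frac{\pi p}2$ and $C(p,p,1)$ are integers, so they avoid $\mathcal Z$. Thus each factor $GB$ in (1.3) has a simple pole at each root.

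By Lemma 4.2(2), $CY=CY_0$ on $\mathcal Z^3$. For $p_1,p_2\in\mathcal Z$, Lemma 4.2(3) gives $C(p_1,p_2,1)Y(p_1,p_2,1)=0$ unless $w(p_1)=w(p_2)$. In that case $p_1=\pm p_2+6j$ for an integer $j$. Then $b(p_1)=\pm b(p_2)+\frac{3\sqrt3}2j$, which forces $j=0$ and $p_1=p_2$. On the diagonal, taking the limit in Lemma 4.2(3) gives
$$
Y(p,p,1)=-\frac{b'(p)}{2\pi}\ne0. \tag{4.2}
$$
In the normalized ratio the residues of $GB$ cancel, leaving
$$
\frac{C(\mathbf p)^2\,C(1,1,1)}{\prod_iC(p_i,p_i,1)}\cdot\frac{Y_0(\mathbf p)^2}{2\prod_iY(p_i,p_i,1)} .
$$
By (4.2), this is (1.1). ∎

*Proof of Theorem 1.1.* By Proposition 2.3 the ratio converges, since $\langle p_*,p_*\rangle\ne0$. The factors $\pi_\delta$ and $r^{-2h}B(p)$ cancel, and so does the dependence on the points, by Möbius covariance. The limit is
$$
\lim_{p\uparrow p_*}\frac{X(p,p,p)}{X(p,p,1)^{3/2}}=|\mathsf C(p_*,p_*,p_*)| .
$$
Numerically, $Y_0(p_*,p_*,p_*)\approx0.00841$ and $b'(p_*)\approx0.6424$. The product of $U$ over its zeros gives about $-49.3$ for the first factor in (1.1). ∎

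## 5 Derivation of the four-point function

### 5.1 Cutting along a white cluster

On $\mathfrak B$ for the points $(0,1,\infty)$, the hole containing $0$ is a filling of a white cluster $W$. Let $D$ now denote the component of $\widehat{\mathbb C}\setminus W$ that contains $0$. Let $\nu$ be the law of $D$ on this event, weighted by the $(-2\Delta)$-th powers of the conformal radii of the holes at $1$ and $\infty$.

For a Jordan domain $D\ni0,x$, let $f(D;x)$ be the expectation of $\mathrm{CR}(0,F_1)^{-2\Delta}\mathrm{CR}(x,F_2)^{-2\Delta}$ in $D$, on the event that $0$, $x$ and the exterior of $D$ lie in distinct holes of a blob. By (P1),
$$
Z(x)=\int f(D;x)\,1_{x\in D}\,\nu(dD).
$$
The local inverse of $x(q)$ at $0$ extends to a univalent function $q_D$ on $D$, because $D$ is simply connected and omits $1$. We define $Z_q$ by restricting the integral to $\{q_D(x)=q\}$.

Write $\rho=\mathrm{CR}(0,D)$. Let $\psi(z)=z+\sum_{j\ge1}c_jz^{j+1}$ map $D$ onto $\rho\mathbb D$, and put
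$$
u(x;h)=\psi'(x)^\Delta\,(\psi(x)/x)^{h-2\Delta}.
$$
By conformal covariance there is a function $\phi\ge0$ with
$$
|x|^{4\Delta}f(D;x)=|u(x;0)|^2\,\phi(|\psi(x)|^2/\rho^2).
$$

We use two linear functionals on functions of $D$. The first is $\Lambda=\int\cdot\;d\nu$. The second, $\Lambda^0$, integrates a function of $D/R$ against $\mu$ over bounded domains $D\ni0$ of capacity $R\in[1,e]$. Thus $\Lambda^0(\rho^{-2h})=N_{8/3}(h)$.

**Lemma 5.1.** *For $h\le-1$, let $\tilde f(h)=\int R^{2h}f(D;1)\,\mu(dD)$, the integral being over bounded $D\ni0,1$. Then*
$$
\frac{2\tilde f(h)\,\Lambda(\rho^{-2h})}{N_{8/3}(h)}=\mathcal D(h).
$$

*Proof.* Apply Lemma 2.1 to $(\mathrm{CR}(z,\ell)/\mathrm{CR}(z,F))^{-2h}$, restricted to $z$ being on the white or on the black side of $\ell$. Call the resulting constants $\Theta_w$ and $\Theta_b$.

Then $\Theta=\Theta_w+S\Theta_b$, so (2.2) gives $\Theta_b=1/B-w\Theta_w$. Also $N_{8/3}\Theta_w=N_6$, so $\Theta_w=c\sin\frac{\pi p}3/\sin\frac{\pi p}2$ for a constant $c$. Since $\Theta_b$ stays bounded as $h\to-\infty$, we must have $c=4/(3\sqrt3)$. Therefore
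$$
N_{8/3}=\frac{3p}{16\pi\sin(\pi p/3)},\qquad B\Theta_w=\frac{\sin(\pi p/3)}{b}. \tag{5.1}
$$

Passing from a filling of $W$ to the component of $\widehat{\mathbb C}\setminus W$ containing $z$ multiplies the moment by $\Theta^*=S\Theta_w+\Theta_b$. Hence, with $X=X(p_\Delta,p_\Delta,p)$, we have $\Lambda(\rho^{-2h})=X\Theta^*$.

Next, $\tilde f$ is a sum over the nested fillings that contain $\infty$ but neither $0$ nor $1$. The largest contributes $X$, and each further one contributes a factor $\Theta^*B$. So $\tilde f=X/(1-B\Theta^*)$. Finally,
$$
1-B\Theta^*=B\Theta_w(w-1/w)=\frac{\sin\pi p}{wb}.
$$
Combining these formulae gives $\mathcal D$. ∎

### 5.2 Ward identities

Move $\partial D$ by $z\mapsto z-\epsilon z^{n+1}$. Let $L_n$ and $\bar L_n$ be the derivatives $\partial_\epsilon$ and $\partial_{\bar\epsilon}$ at $\epsilon=0$, acting on functions of $D$. They form two commuting copies of the Virasoro algebra with $c=0$.

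Expand $-z^{n+1}\psi'=\sum_{j\ge n}a_j\psi^{j+1}$, where the $a_j$ are polynomials in $c_1,c_2,\dots$. Schiffer's variational formula (see [CP14]) gives the first-order changes
$$
d\log\rho=\operatorname{Re}(\epsilon a_0),\qquad
d\psi=-\epsilon\sum_{j\ge1}a_j\psi^{j+1}-\bar\epsilon\sum_{j\ge1}\bar a_{-j}\,\rho^{-2j}\psi^{j+1}.
$$
For $n<0$ the error is uniform when $\rho$ stays in a compact subset of $(0,\infty)$.

These operators therefore preserve the space $\mathcal W_h=\bigoplus_{n\ge0}\rho^{-2(h+n)}\mathbb C[c,\bar c]$. It is graded by $(L_0,\bar L_0)$. The function $\rho^{-2h}$ is primary of weight $(h,h)$, and $c_j$ has weight $(j,0)$. A function of weight $(\lambda,\lambda')$ is $O(\rho^{-\lambda-\lambda'})$, since $|c_j|=O(\rho^{-j})$.

**Lemma 5.2.** *Let $m\ge1$ and let $H\in\mathcal W_h$ have weight $(\lambda,\lambda')$, with $\lambda+m\le-1$ and $\lambda'\le-1$. Then*
$$
\Lambda(L_{-m}H)=(\lambda+(m-1)\Delta)\,\Lambda(H),\qquad\Lambda^0(L_{-m}H)=0,
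$$
*and likewise for $\bar L_{-m}$.*

*Proof.* First multiply $H$ by a smooth cutoff $\chi(\rho)$ with compact support in $(0,\infty)$. For small $\epsilon$, the map $\varphi(z)=z-\epsilon z^{1-m}$ is conformal on a fixed simply connected neighbourhood of $\widehat{\mathbb C}\setminus D$, and $\varphi'(\infty)=1$.

Let $\nu_y$ be the image of $\nu$ under $z\mapsto yz$; this is the same measure with the marked point $1$ moved to $y$. By (P2),
$$
\int(\chi H)(\varphi D)\,\nu(dD)=|\varphi'(1)|^{2\Delta}\int\chi H\,d\nu_{\varphi(1)} .
$$
Differentiating gives $\Lambda(L_{-m}(\chi H))=\Lambda\big((L_0+(m-1)\Delta)(\chi H)\big)$.

For $\Lambda^0$, both $\mu$ and $R$ are invariant under $\varphi$, and the identity follows by homogeneity.

We have $\rho\le4$ under both functionals, and all terms are $O(\rho^2)$. So dominated convergence removes the cutoff. ∎

**Lemma 5.3.** *There are coefficients $d_n(h)$ such that, in the coefficient of each $x^i\bar x^j$ with $h+\max(i,j)\le-1$,*
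$$
\Lambda\big(\rho^{-2h}|u(x;h)|^2\big)=\sum_{n\ge0}d_n(h)\,\Lambda(\rho^{-2(h+n)})\,|x|^{2n}\,|\mathcal F(h+n;x)|^2,
$$
$$
\Lambda^0\big(\rho^{-2h}|u(x;h)|^2\big)=\sum_{n\ge0}d_n(h)\,N_{8/3}(h+n)\,|x|^{2n}.
$$
*Moreover $d_n(h)\ge0$ when $h+n\le-1$.*

*Proof.* At $c=0$, Verma modules of weight less than $-\frac1{24}$ are irreducible, by the Kac formula. So in the stated range the primaries $\rho^{-2(h+n)}$ generate a direct sum of tensor products of Verma modules. Counting dimensions shows that this sum fills each weight space of $\mathcal W_h$ in that range.

The function $O=\rho^{-2h}|x|^{2h-4\Delta}|u(x;h)|^2$ is conformally covariant of weight $\Delta$ at $0$ and at $x$. Hence for $m\ge1$,
$$
L_mO=\big(x^{m+1}\partial_x+\Delta(m+1)x^m\big)O,
$$
and likewise for $\bar L_m$. In an irreducible Verma module these equations determine every level from the top one. So the component of $O$ in the $n$-th summand is a multiple $d_n(h)$ of the standard operator product series.

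By Lemma 5.2, $\Lambda$ acts on that series by the recursion that defines the conformal block. The functional $\Lambda^0$ kills all descendants. This gives both formulae. The coefficient of $|x|^{2n}$ on the left of the second formula is nonnegative, so $d_n(h)\ge0$. ∎

### 5.3 Proof of Theorem 1.3

Let $\hat\phi(h)=\int_0^1\phi(t)t^{-h}\,dt/t$. Fix $D$, change variables to $y=\psi(x)$, and apply Parseval's identity on circles. By the residue theorem,
$$
\frac1\pi\int_Df(D;x)\,|x|^{4\Delta-2\lambda-2}|g|^2\,d^2x=\sum_{i\ge0}\hat\phi(\lambda-i)\,\rho^{-2(\lambda-i)}\,\Big|[x^i]\,g\,u(x;\lambda-i)\Big|^2. \tag{5.2}
$$
Here $g$ stands for $g\circ q_D$, whose Taylor series at $0$ does not depend on $D$.

Apply $\Lambda$ to (5.2). The left side becomes the left side of (1.4). On the right, use Lemma 5.3. All terms are nonnegative, so we may rearrange with $k=i-n$:
$$
\sum_{k\ge0}\Lambda(\rho^{-2(\lambda-k)})\,\Big|[x^k]\,g\,\mathcal F(\lambda-k;x)\Big|^2\sum_{n\ge0}\hat\phi(\lambda-k-n)\,d_n(\lambda-k-n).
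$$

Next apply $\Lambda^0$ to (5.2), with $g=1$ and with $h$ in place of $\lambda$. By the scale and rotation invariance of $\mu$, the left side becomes $2\tilde f(h)$. Lemma 5.3 then gives
$$
\sum_{n\ge0}\hat\phi(h-n)\,d_n(h-n)=\frac{2\tilde f(h)}{N_{8/3}(h)} .
$$
Lemma 5.1 now yields (1.4).

For uniqueness, use the variables $\rho_i$ of Section 2.3 with radii comparable to the distances between the points. They show that $Z(x)$ is $O(|x|^{-4\Delta})$ near $0$, $O(|1-x|^{-4\Delta})$ near $1$, and bounded near $\infty$. Since $\Delta<\frac15$, the function $Z(x)|x(1-x)|^{-6/5}$ is integrable.

Take $g=P(q)\,(x/q)^{\lambda+2/5-2\Delta}(1-x)^{-3/5}$ with $P$ a polynomial. The left side of (1.4) is then the integral of $|P|^2$ against a finite measure on $\mathbb D$. By polarization, (1.4) gives all the moments of this measure, and these determine $Z_q$ almost everywhere.

Finally, let $p\in\mathcal Z$ and put $\varrho=\operatorname{Res}_{h=h(p)}B$. The last factor of $\mathcal D$ equals $-1$ at $p$, so by (5.1),
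$$
\operatorname{Res}\mathcal D=-\frac{2(\operatorname{Res}X)^2}{\varrho\,N_{8/3}} .
$$
On the other hand, (1.3), (4.2) and the value of $A(p,p,1)$ give
$$
\langle p,p\rangle=-\frac{\sqrt3\,\varrho^2\,b'(p)}{2\pi\sin\frac{\pi p}3\sin\frac{\pi p}2}.
$$
Since $\varrho\,b'(p)=\frac{\sqrt3}{16}\,p\sin\frac{\pi p}2$, this equals $-\varrho N_{8/3}/2$. ∎

## 6 Integral identities: proof of Lemma 4.2

**(1)** The integrands of $\widehat T_0$ and $\widehat T_k$ are holomorphic for $0\le\operatorname{Im}s\le\frac\pi6$. Move the contour to $\mathbb R$ and discard the odd parts. This gives
$$
\widehat T_k=\frac{\sin(\pi p_k/3)}{2\pi}\,\Phi_k,\qquad
\widehat T_0=\frac{\sqrt3}{4\pi}\int_{\mathbb R}\frac{e_1e_2e_3\cosh2s}{\sinh^22s\,\sinh3s}\,ds .
$$
Since $\cosh2s/\sinh^22s=-\frac12(1/\sinh2s)'$, integration by parts gives
$$
\widehat T_0=\frac{\sqrt3}{8\pi}\Big(\sum_kp_k\Phi_k-3\Psi\Big).
$$
Adding $\sum_kw(p_k)\widehat T_k$ proves (1).

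**(2)** As $s\to+\infty$, the integrands of $\Psi$ and $\Phi_k$ expand in the exponentials $e^{(\pm k_i-5-4m-6n)s}$. Their continuations therefore have only simple poles, on the hyperplanes $\pm k_i=5+4m+6n$. The function $C$ vanishes on these hyperplanes, so the products are entire.

To evaluate $\Psi$, put $v(s)=\cosh3s/(\sinh2s\,\sinh^23s)$. Then $v(s+i\pi)=-v(s)$. Let $I(k)$ be the integral of $e^{ks}v(s)$ along a line just above $\mathbb R$. Then $(1+e^{i\pi k})I(k)$ is $2\pi i$ times the sum of the residues at $\frac{i\pi}3$, $\frac{2i\pi}3$ and $i\pi$. These residues are
$$
\frac{e^{i\pi k/3}}9\Big(\frac{2ik}{\sqrt3}+\frac43\Big),\qquad
\frac{e^{2i\pi k/3}}9\Big(\frac{2ik}{\sqrt3}-\frac43\Big),\qquad
-e^{i\pi k}\,\frac{3k^2+5}{108}.
$$
Hence the odd part of $I$ is
$$
I_o(k)=\frac{\pi}{\cos\frac{\pi k}2}\Big(\frac{3k^2+5}{108}\sin\frac{\pi k}2-\frac{4k}{9\sqrt3}\cos\frac{\pi k}6+\frac8{27}\sin\frac{\pi k}6\Big).
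$$
We have
$$
e_1e_2e_3=\tfrac14\Big(\sinh k_0s-\sum_{i=1}^3\sinh k_is\Big),\qquad
\prod_i\sin\frac{\pi p_i}3=-\tfrac14\Big(\sin\frac{\pi k_0}3-\sum_{i=1}^3\sin\frac{\pi k_i}3\Big).
$$
Since $J(k)=\frac{3\sqrt3}{8\pi}I_o(k)-\frac2{3\sqrt3}\sin\frac{\pi k}3$, the first two terms of (1.2) add up to $Y_0$.

**(3)** Write $\sigma_i=\sin\frac{\pi p_i}3$ and $w_i=w(p_i)$. Use $b(1)=\frac{3\sqrt3}4$ and $\sinh s\cosh3s-\cosh s\sinh3s=-\sinh2s$. The left side of (3) becomes
$$
\frac{\sigma_1\sigma_2}3-\frac{3\sqrt3}{8\pi}\int_{\mathbb R}\frac{e_1e_2}{\sinh^23s}\,ds .
$$
From $\int_{\mathbb R}\frac{\cosh ks-1}{\sinh^23s}\,ds=\frac23\big(1-\frac{\pi k}6\cot\frac{\pi k}6\big)$, the last integral equals
$$
\frac{2\pi}9\cdot\frac{p_1\sigma_2-p_2\sigma_1}{w_2-w_1}.
$$
Substituting $p_i=\frac4{\sqrt3}\big(b(p_i)-w_i\sigma_i\big)$ cancels the term $\sigma_1\sigma_2/3$ and leaves the right side of (3). ∎
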